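\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Pe}{\mathrm P}
\newcommand{\ex}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\md}{\mathrm d}
\newcommand{\ddp}{\frac{\md}{\md p}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Effect of near-critical noise on a lattice front]{Effect of near-critical noise on a lattice reaction-diffusion front: exponent bounds and the Harris criterion for oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lattice FKPP equation with Wright--Fisher sampling noise and one individual per site, that is, oriented bond percolation in dimension $1+1$. The noise stops the front at a critical parameter $p_c$. We prove explicit bounds on the exponents of this transition. On both sides of $p_c$, the spatial and temporal correlation lengths are $O(|p-p_c|^{-3/2})$ and $O(|p-p_c|^{-5/2})$. The subcritical susceptibility is $O((p_c-p)^{-3})$. The front speed is at most $2\sqrt{\log(p/p_c)}$, and the critical front advances at most a distance of order $n^{5/7}$ in time $n$. In particular $\nu_\perp\le 3/2<2$. Hence directed percolation in dimension $1+1$ violates the Harris criterion: arbitrarily weak spatial disorder changes the exponent of its critical window. The main tool is a new lower bound on the number of pivotal edges.
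\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
The equation of Fisher \cite{F} and of Kolmogorov, Petrovsky and Piskunov \cite{KPP} describes the invasion of a line by an infinitely dense population. Random reproduction in a population of finite density leads instead to
\begin{equation}\label{eq:spde}
\partial_tu=\partial_x^2u+f(u)+\epsilon\,\sigma(u)\dot W,
\end{equation}
where $\dot W$ is a space-time white noise and $\sigma(u)\sim\sqrt u$ near $0$. A central problem is to understand how the front depends on $\epsilon$.

Much is known at the two ends of the range. For small noise, Mueller, Mytnik and Quastel \cite{MMQ} established the correction to the speed predicted by Brunet and Derrida \cite{BD}. Barnes, Mytnik and Sun \cite{BMS} found the power of $\epsilon$ at which the speed diverges for non-Lipschitz $f$, and fully pushed fronts were treated recently in \cite{EFHP}. For large Wright--Fisher noise, the speed was determined by Mueller, Mytnik and Ryzhik \cite{MMR}. Each of these works compares the front with a tractable object, either a deterministic wave or the neutral interface.

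A third regime appears when the population can die out behind the front. For $f(u)=u(1-u)$ and $\sigma(u)=\sqrt u$, Mueller and Tribe \cite{MT} showed that there is a critical noise strength above which the population becomes extinct. Tribe \cite{T} constructed travelling waves below it. Near this threshold there is no tractable object to compare with. \emph{At what rates does the front slow down, and its correlation length grow, as the threshold is approached?} The answer is expected to be given by the universal exponents of directed percolation \cite{Hi}.

We address this question for the standard lattice model of that class. Given $u_n$ with values in $\{0,1\}$, let the $u_{n+1}(x)$ be independent Bernoulli variables with means
\[
\Phi_n(x)=p\,u_n(x-1)+p\,u_n(x+1)-p^2u_n(x-1)u_n(x+1).
\]
Equivalently,
\begin{equation}\label{eq:lattice}
u_{n+1}=\Phi_n+\sqrt{\Phi_n(1-\Phi_n)}\,W_n,
\end{equation}
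where the $W_n(x)$ are conditionally independent, centred and of variance one. Without its noise term, \eqref{eq:lattice} is a KPP recursion that propagates for every $p>1/2$. With the noise, it is oriented bond percolation, and the threshold moves to $p_c\approx0.6447$.

The front speed $V(p)$ satisfies $V(p_c)=0$ and $V(p)\ge2(p-p_c)$, see Durrett \cite{D}. Durrett, Schonmann and Tanaka \cite{DST} defined the spatial and temporal correlation lengths as inverse rates of exponential decay. These are expected to diverge like $|p-p_c|^{-\nu_\perp}$ and $|p-p_c|^{-\nu_\parallel}$. Inequalities among the exponents were obtained by Durrett and Tanaka \cite{DTa}. Duminil-Copin, Tassion and Teixeira \cite{DTT} proved a box-crossing property at $p_c$. They deduced that the critical cluster at time $n$ has width at most $n^{1-c}$, with $c>0$ unspecified. To our knowledge, no explicit upper bound on $\nu_\perp$ or $\nu_\parallel$ was available.

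One explicit value is of particular importance. By the criterion of Harris \cite{Ha}, the transition can be stable under weak static disorder in the habitat only if $\nu_\perp\ge2$. The rigorous counterpart is the theorem of Chayes, Chayes, Fisher and Spencer \cite{CCFS}, which gives this inequality for the finite-size exponent of a disordered system. The physical theory of disordered directed percolation \cite{N,HIV} starts from the numerical observation that $\nu_\perp<2$ in the homogeneous model. We prove this inequality.

\subsection{Main results}
Let $\LL_n=\{x\in\mathbb Z:x+n\text{ is even}\}$ be the $n$-th row. Under $\Pe=\Pe_p$, with $0<p<1$, each edge from $(x,n)$ to $(x\pm1,n+1)$, $x\in\LL_n$, is open with probability $p$, independently. For $A\subset\LL_0$, let $\xi^A_n\subset \LL_n$ be the set of sites reached from $A$ by open oriented paths. Then $u_n=\mathbf 1_{\xi_n^A}$ solves \eqref{eq:lattice}. Put
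\[
R_n=\max\xi_n^{(-\infty,0]},\qquad \theta_n=\Pe(\xi^0_n\neq\emptyset),\qquad \theta=\lim_n\theta_n,\qquad \chi=\sum_{n\ge0}\ex|\xi_n^0| .
\]
Thus $p_c=\inf\{p:\theta(p)>0\}$ and $V(p)=\lim R_n/n$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\begin{theorem}\label{thm:L}
Write $\delta=|p-p_c|$. The following hold for all $n\ge1$ and $L\ge0$.
\begin{itemize}
\item[(a)] If $p>p_c$, then for every finite $A\subset\LL_0$,
\begin{gather*}
\Pe(\xi^A\text{ dies out})\le e^{-3\delta^{3/2}|A|},\qquad \theta_{n-1}-\theta_n\le2e^{-\delta^{5/2}n},\\
\Pe\big(R_n<\tfrac12\delta n-L\big)\le e^{-\delta^{5/2}n-\delta^{3/2}L}.
\end{gather*}
\item[(b)] If $p<p_c$, then $\chi\le C\delta^{-3}$, and
\[
\Pe\big(\xi^0\text{ ever leaves }(-L,L)\big)\le C\delta^{-3}e^{-c\delta^{3/2}L},\qquad \theta_n\le C\delta^{-3}e^{-c\delta^{5/2}n}.
\]
\end{itemize}
\end{theorem}

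\begin{theorem}\label{thm:V}
\leavevmode
\begin{itemize}
\item[(a)] For $p>p_c$ we have $V(p)\le2\sqrt{\log(p/p_c)}$.
\item[(b)] For all $n\ge1$ and $K\ge2$ we have $\Pe_{p_c}(R_n\ge Kn^{5/7})\le CK^{-7/8}$.
\end{itemize}
\end{theorem}

The following table compares these bounds with the series estimates of Jensen \cite{J}.
\begin{center}
\begin{tabular}{lcc}
exponent & proved here & numerical value\\ \hline
spatial correlation length, $\nu_\perp$ & $\le3/2$ & $1.097$\\
temporal correlation length, $\nu_\parallel$ & $\le5/2$ & $1.734$\\
susceptibility, $\gamma$ & $\le3$ & $2.278$\\
front speed & $\ge1/2$ & $0.637$\\
displacement of the critical front & $\le5/7$ & $0.633$
\end{tabular}
\end{center}

We now state the consequence for disorder. Let $(\zeta_x)_{x\in\mathbb Z}$ be i.i.d.\ with a density $g$ supported in $[-1,1]$ such that $\sqrt g\in C^1(\mathbb R)$. Put $I_g=\int (g')^2/g<\infty$. Under the averaged law $\mathbb P_{p,\eta}$, the edges between columns $x$ and $x+1$ are open with probability $p+\eta\zeta_x$, independently given $\zeta$. Let $H_L$ be the event that an open path crosses $[0,L]\times[0,L^2]$ from left to right.

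\begin{corollary}\label{cor:H}
\leavevmode
\begin{itemize}
\item[(a)] There is $K<\infty$ such that, with $\delta_L=K(L^{-1}\log L)^{2/3}$,
\[
\Pe_{p_c-\delta_L}(H_L)\to0\quad\text{and}\quad \Pe_{p_c+\delta_L}(H_L)\to1\qquad\text{as }L\to\infty.
\]
\item[(b)] For every $\eta>0$, the function $p\mapsto\mathbb P_{p,\eta}(H_L)$ on $(\eta,1-\eta)$ has slope at most $\eta^{-1}\sqrt{I_gL}$.
\end{itemize}
\end{corollary}

The critical window therefore has width at most $L^{-2/3+o(1)}$ without disorder, and at least of order $L^{-1/2}$ with disorder of any strength. Part (b) is the argument of \cite{CCFS}; the new part is (a).

\begin{remark*}
The proofs use the fact that two open paths cannot cross without meeting. They do not cover the SPDE \eqref{eq:spde}, for which we expect the same bounds. They also do not prove that the exponents exist, or identify the critical behaviour of the disordered model.
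\end{remark*}

\subsection{Proof strategy}
An upper bound on a correlation length amounts to a lower bound on a number of pivotal edges. Ours is the inequality
\begin{equation}\label{eq:key}
-\ddp\log\Pe(A\not\to B)\ \ge\ \frac1{p(1-p)}\sum_{x\in A}\Pe(x\to B),
\end{equation}
where $A\subset\LL_0$ and $B$ is a half-line in a later row.

As in \cite{DT}, we condition on the cluster of $A$ and count the edges on its boundary that are connected to $B$. With time reversed, we are counting particles that start in $B$ and are absorbed by a fixed obstacle. We show that an obstacle of any shape absorbs at least as many particles as a flat one.

The difficulty is that the obstacle has valleys on all scales. Losing a constant factor on each scale would destroy the exponent. We avoid any loss through an exact monotonicity: when a population confined to a corridor is cut down to a subinterval, its expected progeny \emph{per particle} does not decrease (Lemma \ref{lem:cut}). This lets us send a unit flow down the tree of valleys.

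The monotonicity comes from alternately resampling the leftmost and the rightmost open path. This device is due to van den Berg, H\"aggstr\"om and Kahn \cite{BHK,BHK2} and to Andjel and Gray \cite{AG}. It also yields an upper bound on the number of pivotal edges. The two bounds combine into a fluctuation-response inequality for the front:
\begin{equation}\label{eq:FR}
\theta_n\Var(R_n)\ \le\ \ddp\ex R_n\ \le\ \frac{2n}{p^2\theta_n^2}.
\end{equation}

To turn these inequalities into exponents, we need a lower bound on $\theta$. We use $V\le p\theta^2$, which we derive from a convolution identity for the two-point function. That identity is a form of Euler's formula, whose use in percolation goes back to Sykes and Essam \cite{SE}. Inequalities between $V$ and $\theta$ go back to \cite{G,DTa}, and we claim no priority for this ingredient.

\subsection{Paper outline}
Section \ref{sec:P} collects notation and known facts. Section \ref{sec:L} states three propositions and deduces Theorem \ref{thm:L} and Corollary \ref{cor:H} from them. Theorem \ref{thm:V} is proved in Section \ref{sec:V}. The three propositions are proved in Sections \ref{sec:low}--\ref{sec:hole}.

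\section{Preliminary}\label{sec:P}
Intervals and sums of sites are always taken within the relevant row. The model is invariant under lattice translations, under $x\mapsto-x$, and under time reversal. We identify a configuration $\omega$ with its set of open edges, and we use Russo's formula and the Harris--FKG inequality freely. Write
\[
R^0_n=\max\xi_n^0\quad(\max\emptyset=-\infty),\qquad \tau_n(x)=\Pe(x\in\xi^0_n),\qquad m_n=\ex|\xi_n^0|.
\]
By a union bound over the site visited at an intermediate time, $\sum_x\tau_n(x)e^{\lambda x}$ is submultiplicative in $n$ for each $\lambda\in\mathbb R$.

A \emph{path} is a sequence $\pi_k\in\LL_k$, indexed by an interval of times, with $|\pi_{k+1}-\pi_k|=1$. Paths are ordered pointwise. By parity, two paths cannot exchange order without meeting. An edge that is not on $\pi$ lies either to the left or to the right of $\pi$. The maximum $\sigma\vee\pi$ is a path, and
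\begin{equation}\label{eq:max}
\text{each edge of $\sigma\vee\pi$ is an edge of $\pi$, or an edge of $\sigma$ to the right of $\pi$.}
\end{equation}
The mirror statement holds for $\sigma\wedge\pi$.

\begin{lemma}\label{lem:basic}
For $n\ge1$ and $x\in\LL_n$,
\begin{gather}
\Pe(R^0_n\ge x)\ge\theta_n\Pe(R_n\ge x),\label{eq:b1}\\
\theta_n^2\,\Pe(R_n\ge x)\Pe(R_n\ge-x)\le\tau_n(x)\le\min\big\{\theta_{\lfloor n/2\rfloor}^2,\ \Pe(R_n\ge|x|)\big\},\label{eq:b2}\\
\theta_{n-1}-\theta_n\le2\Pe(R_n<0).\label{eq:b3}
\end{gather}
\end{lemma}
\begin{proof}
Consider open paths from row $0$ to row $n$. Let $\pi^1$ start at $0$, let $\pi^2$ end at $x$, let $\pi^3$ go from $(-\infty,0]$ to $[x,\infty)$, and let $\pi^4$ go from $[0,\infty)$ to $(-\infty,x]$. Then $\pi^1\vee\pi^3$ goes from $0$ to $[x,\infty)$, and $(\pi^2\vee(\pi^1\wedge\pi^4))\wedge(\pi^1\vee\pi^3)$ goes from $0$ to $x$. Harris--FKG now gives \eqref{eq:b1} and the lower bound in \eqref{eq:b2}. The upper bound follows from the independence of the two halves of the time interval, and from reflection.

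For \eqref{eq:b3}, suppose that an open path $\pi$ joins $0$ to row $n-1$, and that $\xi_n^0=\emptyset$. Open paths from row $0$ to row $n$ must avoid $\pi$. Those starting in $(-\infty,0]$ end to the left of $\pi_{n-1}$, and those starting in $[0,\infty)$ end to its right. Hence either $\{R_n<0\}$ or its mirror image occurs.
\end{proof}

We use the following two published results.

\begin{theorem}[\cite{D}]\label{thm:D}
For $p\ge p_c$, almost surely $R_n/n\to V(p)=\lim\ex R_n/n=\inf\ex R_n/n$. The function $V$ is continuous on $[p_c,1)$, with $V(p_c)=0$ and $V(p)\ge2(p-p_c)$. For $p<p_c$, the sequence $\theta_n$ decays exponentially, so that $\chi<\infty$.
\end{theorem}

\begin{theorem}[upper bounds in the box-crossing property, \cite{DTT}]\label{thm:DTT}
There are $c_1>0$ and positive integers $b_n$ such that, at $p_c$ and for all large $n$, each of the following events has probability at most $1-c_1$: an open path crosses $[0,b_n]\times[0,3n]$ from left to right; an open path crosses $[0,3b_n]\times[0,n]$ from bottom to top.
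\end{theorem}

A path from $(-\infty,0]\times\{0\}$ to $[0,\infty)\times\{n\}$ crosses $[0,b_n]\times[0,n]$ or $[-b_n,0]\times[0,n]$ from left to right, or else stays in $(-b_n,b_n)\times[0,n]$. Each of these three events is contained in a lattice translate of an event in Theorem \ref{thm:DTT}. By Harris--FKG, there is $c_0>0$ with
\begin{equation}\label{eq:crit}
\Pe_{p_c}(R_n<0)\ge c_0,\qquad n\ge1.
\end{equation}
This is our only use of Theorem \ref{thm:DTT}.

The next lemma adapts to a single seed the argument by which $V(p)\ge2(p-p_c)$ is proved in \cite{D}.

\begin{lemma}\label{lem:push}
For $y\in\LL_n$ we have $\sum_{j\ge y}\ddp\Pe(R_n^0\ge j)\ge n\,\Pe(R_n^0\ge y)$.
\end{lemma}
\begin{proof}
Fix $0\le t<n$, condition on the edges up to row $t$, and suppose that $R_t^0=x>-\infty$. The edge from $(x,t)$ to $(x+1,t+1)$ is pivotal for $\{R^0_n\ge j\}$ whenever $[j,\infty)\times\{n\}$ is reached from $(-\infty,x+1]\times\{t+1\}$ but not from $(-\infty,x-1]\times\{t+1\}$. This has probability
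\[
\Pe(R_{n-t-1}\ge j-x-1)-\Pe(R_{n-t-1}\ge j-x+1).
\]
The sum over $j\ge y$ telescopes to $\Pe(R_{n-t-1}\ge y-x-1)$, which is at least the conditional probability of $\{R_n^0\ge y\}$. Take expectations and sum over $t$.
\end{proof}

\section{Proof of Theorem \ref{thm:L} and Corollary \ref{cor:H}}\label{sec:L}
We first state the three propositions on which both theorems rest. The first is \eqref{eq:key}, and is proved in Section \ref{sec:low}.

\begin{proposition}\label{prop:low}
Let $A\subset\LL_0$ be finite, let $n\ge1$, and let $B$ be either $\LL_n$ or a half-line in $\LL_n$. Then \eqref{eq:key} holds.
\end{proposition}

Only finitely many sites of $(-\infty,0]$ can reach $[y,\infty)\times\{n\}$, and $1/(p(1-p))\ge4$. Hence, by translation invariance and \eqref{eq:b1}, for every real $y$,
\begin{equation}\label{eq:front}
-\ddp\log\Pe(R_n<y)\ \ge\ 4\sum_{j\ge y}\Pe(R^0_n\ge j)\ \ge\ 4\theta_n\sum_{j\ge y}\Pe(R_n\ge j).
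\end{equation}

The second proposition is proved in Section \ref{sec:up}. It is needed only for Theorem \ref{thm:V}.

\begin{proposition}\label{prop:up}
For $n\ge1$ we have $\ddp\ex R_n=2\sum_{y}\ddp\Pe(R_n\ge y)\le 2n/(p\theta_n)^2$.
\end{proposition}

The third is proved in Section \ref{sec:hole}. Put $G(z,\lambda)=\sum_{n,x}\tau_n(x)z^ne^{\lambda x}$ for $z\ge0$ and $\lambda\in\mathbb R$.

\begin{proposition}\label{prop:hole}
There are numbers $w_n(x)=w_n(-x)\ge0$, $n\ge2$, depending on $p$, such that whenever $G(z,\lambda)<\infty$,
\begin{equation}\label{eq:hole}
\frac1{G(z,\lambda)}=1-2pz\cosh\lambda+\sum_{n\ge2}\sum_xw_n(x)z^n\cosh(\lambda x).
\end{equation}
\end{proposition}

In particular, wherever $G$ is finite, $z\mapsto1/G(z,0)$ is convex, and
\begin{equation}\label{eq:tilt}
\frac1{G(z,0)}-\frac1{G(z,\lambda)}\le2pz(\cosh\lambda-1).
\end{equation}

\begin{lemma}\label{lem:Vtheta}
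For $p>p_c$ we have $V(p)\le p\,\theta(p)^2$. Consequently $\theta(p)\ge\sqrt{2(p-p_c)}$.
\end{lemma}
\begin{proof}
Let $x_n\in\LL_n$ with $x_n/n\to v$. By \eqref{eq:b2} and Theorem \ref{thm:D}, $\tau_n(x_n)$ tends to $\theta^2$ if $|v|<V$, and to $0$ if $|v|>V$. Also $\tau_n(x)\le\mathbf 1_{|x|\le n}$, and the lattice has density $1/2$. For $a\in\{0,1/2\}$, dominated convergence gives
\[
\lim_{h\downarrow0}h^2G(e^{-h},ah)=\frac{\theta^2}2\int_0^\infty\!\!\int_{-Vt}^{Vt}e^{-t+ax}\,\md x\,\md t=\frac{\theta^2V}{1-a^2V^2}.
\]
Take $z=e^{-h}$ and $\lambda=h/2$ in \eqref{eq:tilt}, divide by $h^2$, and let $h\downarrow0$. We obtain $V/(4\theta^2)\le p/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}(a)]
Integrate \eqref{eq:key} with $B=\LL_n$ from $p_c$ to $p$. By Lemma \ref{lem:Vtheta},
\[
-\log\Pe_p(\xi_n^A=\emptyset)\ge4|A|\int_0^\delta\sqrt{2s}\,\md s\ge3\delta^{3/2}|A|.
\]
Letting $n\to\infty$ gives the first bound.

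At the parameter $p_c+s$, Theorem \ref{thm:D} gives
\[
\sum_{j\ge y}\Pe(R_n\ge j)\ge\tfrac12(\ex R_n-y)\ge\tfrac12(2sn-y).
\]
Integrating \eqref{eq:front} with $y=\frac12\delta n-L$, we find
\begin{align*}
-\log\Pe_p(R_n<y)&\ge2\int_0^\delta\sqrt{2s}\,\big(2sn-\tfrac12\delta n+L\big)\md s\\
&=\tfrac{14\sqrt2}{15}\,\delta^{5/2}n+\tfrac{4\sqrt2}3\,\delta^{3/2}L.
\end{align*}
Both constants exceed $1$, which proves the bound on $R_n$. The bound on $\theta_{n-1}-\theta_n$ then follows from \eqref{eq:b3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}(b)]
Put $U_n(p)=\sum_{j\ge0}\Pe_p(R_n^0\ge j)$. This is increasing in $p$.

\emph{Step 1.} We show that, for $n\ge1$,
\begin{equation}\label{eq:U}
U_n(p)\le C\delta^{-1}\quad\text{and}\quad n\theta_n(p)\le C\delta^{-2}.
\end{equation}
Integrate the first inequality of \eqref{eq:front}, with $y=0$, from $p$ to $p_c$. Together with \eqref{eq:crit} this gives $c_0\le e^{-4\delta U_n(p)}$, which is the first bound. By Lemma \ref{lem:push} and reflection, $U_n'\ge n\Pe(R_n^0\ge0)\ge n\theta_n/2$. Hence $\delta n\theta_n(p)/4\le U_n(p+\delta/2)\le C\delta^{-1}$.

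\emph{Step 2.} We show that $M:=\sup_{N\ge1}Nm_N\le C\delta^{-3}$. Write $N=n+k$. The set of sites in row $n$ connected to $(x,N)$ is independent of $\xi^0_n$, and has the law of $x+\xi_k^0$. Therefore $m_N=\ex|\xi_n^0-\xi'|$, where $\xi'$ is an independent copy of $\xi^0_k$ and $\xi^0_n-\xi'$ is the set of differences.

Define the span of a set as the number of sites of its row between its minimum and its maximum, inclusive. The empty set has span $0$. The expected span of $\xi_n^0$ is at most $2U_n$. The difference set is empty unless both sets are nonempty, and its size is at most the sum of their spans. Thus
\[
m_N\le2U_n\theta_k+2U_k\theta_n.
\]
For $N\ge2$, take $n=\lfloor N/2\rfloor$ and apply \eqref{eq:U}. For $N=1$, note that $m_1\le2$.

\emph{Step 3.} We show that $\chi\le\max\{8,6M\}$. Write $G(z)=G(z,0)$, so that $G(1)=\chi<\infty$. Since $m_n\le n+1$, we have $G(1/2)\le4$. If $\chi>8$, there is therefore $h\in(0,1/2)$ with $G(1-h)=\chi/2$. Convexity of $1/G$ gives $G(1-2h)\le\chi/3$. Hence
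\[
\chi/6\le G(1-h)-G(1-2h)\le\sum_{n\ge1}m_n\,nh(1-h)^{n-1}\le M.
\]

\emph{Step 4.} Let $\lambda=\frac12\chi^{-1/2}\le\frac12$. We show that $G(1,\lambda)\le2\chi$. We have $2(\cosh\lambda-1)\le2\lambda^2=1/(2\chi)$. So \eqref{eq:tilt} gives $G(z,\lambda)\le2\chi$ for every $z\le1$ at which $G(z,\lambda)$ is finite.

Let $z_*>0$ be the radius of convergence of $G(\cdot,\lambda)$. Its coefficients are submultiplicative, so the $n$-th one is at least $z_*^{-n}$. Thus $G(z,\lambda)\to\infty$ as $z\uparrow z_*$. This forces $z_*>1$, and the claim follows.

In particular, $\xi^0$ leaves $(-L,L)$ with probability at most $4\chi e^{-\lambda L}$. With Steps 2 and 3, this proves the first two bounds.

\emph{Final Step.} Let $p'=p+\delta/2$ and $\lambda=\frac12\chi(p')^{-1/2}\ge c\delta^{3/2}$. Multiply the inequality of Lemma \ref{lem:push} by $e^{\lambda y}$ and sum over $y\in\LL_n$. This gives
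\[
\ddp\log\ex e^{\lambda R_n^0}\ge n(1-e^{-2\lambda})\ge n\lambda.
\]
Integrating from $p$ to $p'$, and using Step 4 at $p'$, we obtain
\[
\tfrac12\theta_n(p)\le\ex_pe^{\lambda R_n^0}\le e^{-n\lambda\delta/2}\,\ex_{p'}e^{\lambda R^0_n}\le2\chi(p')e^{-n\lambda\delta/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H}]
(a) By Theorem \ref{thm:L}(b) and a union bound over the starting point,
\[
\Pe_{p_c-\delta_L}(H_L)\le CL^2\delta_L^{-3}L^{-cK^{3/2}}.
\]
This tends to $0$ if $K$ is large. Next, $\{R_{L^2}\ge L\}\subset H_L$, and $\frac12\delta_LL^2\ge L$ for large $L$. So Theorem \ref{thm:L}(a) gives $1-\Pe_{p_c+\delta_L}(H_L)\le\exp(-\delta_L^{5/2}L^2)\to0$.

(b) The quenched probability of $H_L$ is a function $F\in[0,1]$ of the $L$ parameters $p+\eta\zeta_x$, $0\le x<L$. Differentiating their joint density in $p$ gives
\[
\ddp\mathbb P_{p,\eta}(H_L)=-\eta^{-1}\ex\Big[F\sum_{x=0}^{L-1}\frac{g'(\zeta_x)}{g(\zeta_x)}\Big].
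\]
The summands are independent and centred, with variance $I_g$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:V}}\label{sec:V}
\begin{proof}[Proof of Theorem \ref{thm:V}(a)]
Let $p_c<p_1<p_2<1$. Integrate the bound of Proposition \ref{prop:up}, divide by $n$, and let $n\to\infty$. By Lemma \ref{lem:Vtheta},
\[
0\le V(p_2)-V(p_1)\le\int_{p_1}^{p_2}\frac{2\,\md p}{p^2\theta(p)^2}\le\int_{p_1}^{p_2}\frac{2\,\md p}{pV(p)}.
\]
So $V$ is locally Lipschitz on $(p_c,1)$, and $(V^2)'\le4/p$ almost everywhere. Since $V(p)\to0$ as $p\downarrow p_c$, we get $V(p)^2\le4\log(p/p_c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V}(b)]
\emph{Step 1.} We verify \eqref{eq:FR}. The upper bound is Proposition \ref{prop:up}. By \eqref{eq:front},
\[
\ddp\ex R_n\ge8\theta_n\sum_{y\le j}\Pe(R_n<y)\Pe(R_n\ge j).
\]
Each summand is the covariance of $\mathbf 1_{R_n\ge y}$ and $\mathbf 1_{R_n\ge j}$. The sum of these covariances over all pairs $y,j\in\LL_n$ is $\Var(R_n)/4$. This gives the lower bound.

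From now on $p=p_c$. Let $y\ge2$ and $q=\Pe(R_n\ge y)$. Comparing two independent copies of $R_n$ shows that $\Var(R_n)\ge y^2q\,\Pe(R_n<0)$. So \eqref{eq:FR} and \eqref{eq:crit} give
\begin{equation}\label{eq:q1}
y^2q\le Cn\theta_n^{-3}.
\end{equation}

\emph{Step 2.} We show that $(m_k)$ is nondecreasing and subadditive. First, $m_k\ge1$ for all $k$. Otherwise $m_k<1$ would also hold at some $p>p_c$, and submultiplicativity would give $\theta(p)=0$.

Hence $G(z,0)\to\infty$ as $z\uparrow1$, and \eqref{eq:hole} yields $\sum_{k,x}w_k(x)=2p_c-1$. Put $\bar w_j=\sum_{k>j}\sum_xw_k(x)$. Then \eqref{eq:hole} becomes
\[
\frac1{G(z,0)}=(1-z)\Big(1-\sum_{j\ge1}\bar w_jz^j\Big),\qquad0\le z<1.
\]
Positivity forces $\sum_j\bar w_j\le1$. Thus $m_k$ is the expected number of renewals in $[0,k]$ for a renewal process with the (possibly defective) step law $(\bar w_j)$. The claim follows.

\emph{Step 3.} We show that $m_n\le Cn\theta_n^4$. Let $N=2n$ and $z=e^{-1/N}$. By Step 2, $m_k\le(1+k/N)m_N$, so $G(z,0)\le CNm_N$. Dividing \eqref{eq:tilt} by $\lambda^2$ and letting $\lambda\to0$ gives
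\begin{equation}\label{eq:second}
\sum_{k,x}x^2\tau_k(x)z^k\le2G(z,0)^2\le CN^2m_N^2.
\end{equation}
Put $\ell=m_N/(4\theta_n^2)$, and suppose first that $\ell\ge1$. For $N\le k\le2N$ we have $m_k\ge m_N$, and $\tau_k\le\theta_n^2$ by \eqref{eq:b2}. At most $2\ell$ sites of a row satisfy $|x|<\ell$, so $\sum_xx^2\tau_k(x)\ge\ell^2m_N/2$. Now \eqref{eq:second} gives $\ell^2\le CNm_N$, that is, $\ell\le Cn\theta_n^2$.

If $\ell<1$, then $\theta_n^2>1/4$ and the same bound is trivial. In both cases $m_n\le m_N=4\ell\theta_n^2\le Cn\theta_n^4$.

\emph{Final Step.} Summing the lower bound in \eqref{eq:b2} over $|x|\le y$ gives $m_n\ge\frac12y\theta_n^2q^2$. By Step 3, $yq^2\le Cn\theta_n^2$. Multiply the cube of this inequality by the square of \eqref{eq:q1}. The result is $y^7q^8\le Cn^5$. Take $y=Kn^{5/7}$.
\end{proof}

\section{Proof of Proposition \ref{prop:low}}\label{sec:low}
A \emph{corridor} is a sequence $S=(I_0,\dots,I_n)$ of intervals $I_k\subset\LL_k$, possibly unbounded. We write $\pi\in S$ if $\pi$ is a path with $\pi_k\in I_k$ for all $k$. We only consider corridors that contain finitely many paths.

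Let $E_S$ be the event that some path in $S$ is open. On $E_S$, let $\Gamma^-_S$ and $\Gamma^+_S$ be the least and the greatest open path in $S$. Write $S'\le S$ if
\[
\pi'\wedge\pi\in S'\quad\text{and}\quad\pi'\vee\pi\in S\qquad\text{for all }\pi'\in S',\ \pi\in S.
\]
This holds if, for each $k$, both endpoints of $I'_k$ are at most the corresponding endpoints of $I_k$.

The following lemma is in the spirit of \cite{AG,BHK,BHK2}. In this section we use it with $D$ equal to the whole space. The general case is needed in Section \ref{sec:up}.

\begin{lemma}\label{lem:compare}
Let $S'\le S$ be corridors, each containing a path. Let $D$ be a decreasing event depending on finitely many edges, with $\Pe(E_S\cap D)>0$. Assume that for each $\pi\in S$, the event $D_\pi=\{\omega:\omega\cup\pi\in D\}$ depends only on the edges to the left of $\pi$. Put $\mathrm Q=\Pe(\,\cdot\mid E_S\cap D)$. Then:
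\begin{enumerate}
\item under $\mathrm Q$, given $\Gamma_S^-=\pi$, the edges to the right of $\pi$ have their original product law;
\item the law of $\Gamma^-_{S'}$ under $\Pe(\,\cdot\mid E_{S'})$ is stochastically smaller than the law of $\Gamma^-_S$ under $\mathrm Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1.} By the mirror image of \eqref{eq:max}, the event $\{\Gamma_S^-=\pi\}\cap D$ depends only on the edges on or to the left of $\pi$. This proves (1). Similarly, $\{\Gamma^+_S=\pi\}$ depends only on the edges on or to the right of $\pi$. So under $\mathrm Q$, given $\Gamma_S^+=\pi$, the edges to the left of $\pi$ have the law $\Pe(\,\cdot\mid D_\pi)$.

Moreover, $\Gamma_S^+(\omega\cup\pi)$ depends only on the edges to the right of $\pi$, and $\Gamma^-_S(\omega\cup\pi)$ only on those to the left. Consider the two random maps
\[
\pi\mapsto\Gamma_S^+(\omega\cup\pi),\quad\omega\sim\Pe;\qquad\qquad\pi\mapsto\Gamma_S^-(\omega\cup\pi),\quad\omega\sim\Pe(\,\cdot\mid D_\pi).
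\]
The first sends the $\mathrm Q$-law of $\Gamma_S^-$ to that of $\Gamma_S^+$, and the second sends it back. Their composition defines a Markov chain for which the $\mathrm Q$-law of $\Gamma^-_S$ is stationary.

Define a chain on $S'$ in the same way, with no event $D$. From every state, this second chain jumps to the least path of $S'$ with positive probability. It therefore converges to its stationary law, which is the law of $\Gamma^-_{S'}$ given $E_{S'}$.

\emph{Step 2.} Let $\pi'\in S'$ and $\pi\in S$ with $\pi'\le\pi$. We claim that
\[
\Gamma^+_{S'}(\omega\cup\pi')\le\Gamma^+_S(\omega\cup\pi),\qquad\Gamma^-_{S'}(\omega'\cup\pi')\le\Gamma^-_S(\omega\cup\pi)\quad\text{if }\omega\subset\omega'.
\]
Let $\sigma\in S'$ be open in $\omega\cup\pi'$. An edge of $\sigma$ to the right of $\pi$ is not on $\pi'$, so it belongs to $\omega$. By \eqref{eq:max}, the path $\sigma\vee\pi\in S$ is open in $\omega\cup\pi$. This gives the first inequality. Likewise, if $\sigma\in S$ is open in $\omega\cup\pi$, then $\sigma\wedge\pi'\in S'$ is open in $\omega'\cup\pi'$. This gives the second.

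\emph{Final Step.} By Harris--FKG, $\Pe(\,\cdot\mid D_\pi)$ is stochastically smaller than $\Pe$. By Step 2, the two chains can therefore be coupled so as to preserve their order. Start the chain on $S$ from the $\mathrm Q$-law of $\Gamma_S^-$. Start the chain on $S'$ from the least path of $S'$, which lies below every path of $S$ because $S'\le S$. Letting the number of steps tend to infinity proves (2).
\end{proof}

For a corridor $S$ with $I_0$ finite, let $\xi^S$ be the set of endpoints of its open paths. For a finite subset $A$ of a row and $s\ge0$, let $F_s(A)$ be the expected number of sites reached from $A$ in $s$ unrestricted steps. In particular $F_0(A)=|A|$.

\begin{lemma}\label{lem:cut}
For every such corridor $S$, every interval $J$ and every $s\ge0$,
\[
\ex F_s(\xi^S\cap J)\cdot\ex|\xi^S|\ \ge\ \ex F_s(\xi^S)\cdot\ex|\xi^S\cap J|.
\]
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $\psi(x)=\Pe(x\in\xi^S)$. For $\psi(x)>0$, let $\mu_x$ be the conditional law, given $x\in\xi^S$, of $(\xi^S-x)\cap(0,\infty)$. We show that $\mu_x$ is stochastically decreasing in $x$, with sets ordered by inclusion.

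Let $x<x'$, and let $S'$ be the translate of $S$ by $x-x'$. Let $T$ and $T'$ be obtained from $S$ and $S'$ by replacing the last interval with $\{x\}$. Then $S'\le S$ and $T'\le T$.

Fix $\pi\in T$. By \eqref{eq:max}, the set $\xi^S(\omega\cup\pi)\cap(x,\infty)$ depends only on the edges to the right of $\pi$. By Lemma \ref{lem:compare}(1), this set, shifted by $-x$, has law $\mu_x$ when $\omega\sim\Pe$ and $\pi$ is an independent path with the law of $\Gamma^-_T$ given $E_T$. In the same way, $\mu_{x'}$ is obtained from $S'$ and a path $\pi'$ with the law of $\Gamma^-_{T'}$ given $E_{T'}$.

By Lemma \ref{lem:compare}(2) we may take $\pi'\le\pi$, and we use the same $\omega$ for both. Suppose that $\sigma\in S'$ is open in $\omega\cup\pi'$ and ends at $y>x$. Then $\sigma\vee\pi\in S$ is open in $\omega\cup\pi$ and also ends at $y$. This proves the claim.

\emph{Step 2.} We prove the lemma for $J=[i,\infty)$. Count each descendant of a set $A$ at its rightmost ancestor in $A$. By translation invariance,
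\[
F_s(A)=\sum_{x\in A}\Delta\big((A-x)\cap(0,\infty)\big),\qquad\text{where }\Delta(Y)=\ex|\xi_s^0\setminus\xi_s^Y|.
\]
The function $\Delta$ is decreasing. By Step 1, $d(x)=\int\Delta\,\md\mu_x$ is nondecreasing in $x$. Now
\[
\ex F_s(\xi^S\cap J)=\sum_{x\ge i}\psi(x)d(x),\qquad\ex|\xi^S\cap J|=\sum_{x\ge i}\psi(x).
\]
The $\psi$-average of $d$ over $[i,\infty)$ is at least its $\psi$-average over the whole row. This is the desired inequality.

\emph{Final Step.} By reflection, the lemma holds for $J=(-\infty,j]$. For $J=[i,j]$, note that $\xi^S\cap[i,\infty)$ is again the set of endpoints of a corridor. Apply the two one-sided cases in succession.
\end{proof}

The next lemma compares a general obstacle with a flat one. For a set $\cC$ of vertices in rows $0,\dots,n$, let $\partial\cC$ be the set of edges $(u,v)$ within these rows such that $u\in\cC$ and $v\notin\cC$.

\begin{lemma}\label{lem:obstacle}
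Let $A,n,B$ be as in Proposition \ref{prop:low}. Let $\cC$ be a deterministic set of vertices in rows $0,\dots,n$ that is disjoint from $B$ and whose trace on row $0$ is $A$. Assume that each vertex of $\cC$ is the endpoint of a path contained in $\cC$ that starts in row $0$. Then
\[
p\sum_{(u,v)\in\partial\cC}\Pe(v\to B\text{ avoiding }\cC)\ \ge\ \sum_{x\in A}\Pe(x\to B).
\]
\end{lemma}
\begin{proof}
We reverse time, and say that row $n-d$ has \emph{depth} $d$. Lemma \ref{lem:cut} applies to the reversed model. Fix a nonempty finite interval $B'\subset B$, and put $a_d=F_d(B')$.

\emph{Step 1.} We build a tree of corridors. Partition the row at each depth $d\in\{1,\dots,n\}$ into \emph{cells}. These are the single vertices of $\cC$ and the maximal intervals disjoint from $\cC$.

The root of the tree is the corridor $(B')$, of depth $0$. The children of a corridor of depth $d$ are obtained by appending a cell of depth $d+1$. A corridor is a leaf, and has no children, if its last cell is a vertex of $\cC$ or if its depth is $n$. The tree is finite because $\cC$ is finite.

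We claim that a vertex $v\notin\cC$ is the endpoint of a path in at most one corridor of the tree. Otherwise, two paths avoiding $\cC$ would end at $v$ and lie in different cells at some smaller depth. At that depth a vertex of $\cC$ lies strictly between them. By assumption, a path in $\cC$ leads from this vertex to depth $n$. It stays strictly between the two paths, so they cannot meet at $v$. This proves the claim.

\emph{Step 2.} For a corridor $S$ of depth $d$, define
\[
\kappa(S)=\min_{0\le s\le n-d}\frac{\ex F_s(\xi^S)}{a_{d+s}}.
\]
The root has $\kappa=1$. We show that if $S$ is not a leaf, then the sum of $\kappa$ over its children is at least $\kappa(S)$.

We may assume that $\kappa(S)>0$. Let $S^+$ be $S$ with the whole next row appended, and let $Z=\xi^{S^+}$. For $0\le s\le n-d-1$, the Markov property gives
\[
\ex F_s(Z)=\ex F_{s+1}(\xi^S)\ge\kappa(S)\,a_{d+1+s}.
\]
The child with last cell $J$ has the set of endpoints $Z\cap J$. By Lemma \ref{lem:cut}, its value of $\kappa$ is at least $\kappa(S)\,\ex|Z\cap J|/\ex|Z|$. Summing over $J$ proves the claim.

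Iterating down the tree, and taking $s=0$ at the leaves, we get
\begin{equation}\label{eq:flow}
1\le\sum_{S\text{ leaf}}\frac{\ex|\xi^S|}{a_{\operatorname{depth}(S)}}.
\end{equation}

\emph{Step 3.} We bound the two kinds of leaves. Leaves whose last cell is disjoint from $\cC$ have depth $n$. By Step 1, their sets of endpoints are disjoint subsets of $\LL_0\setminus A$. Their contribution to \eqref{eq:flow} is therefore at most
\[
\frac1{a_n}\sum_{x\in\LL_0\setminus A}\Pe(x\to B')=1-\frac1{a_n}\sum_{x\in A}\Pe(x\to B').
\]

For any other leaf, a path in it ends by traversing an edge $(u,v)\in\partial\cC$ backwards. By Step 1, each such edge is used by at most one leaf. These leaves therefore contribute at most
\[
\sum_{(u,v)\in\partial\cC}\frac{p\,\Pe(v\to B\text{ avoiding }\cC)}{a_{\operatorname{depth}(u)}}.
\]

\emph{Final Step.} Combining Step 3 with \eqref{eq:flow},
\[
\sum_{x\in A}\Pe(x\to B')\le p\sum_{(u,v)\in\partial\cC}\frac{a_n}{a_{\operatorname{depth}(u)}}\,\Pe(v\to B\text{ avoiding }\cC).
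\]
Let $B'$ increase to $B$. For fixed $d$ we have $a_d/|B'|\to\theta_d$, so $a_n/a_d\to\theta_n/\theta_d\le1$. Both sums are finite, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Let $\cC_A$ be the set of vertices in rows $0,\dots,n$ reached from $A$. On $\{A\not\to B\}$, an edge $(u,v)$ is pivotal exactly when it belongs to $\partial\cC_A$ and $v\to B$ avoiding $\cC_A$.

The event $\{\cC_A=\cC\}$ depends only on the edges that start in $\cC$. It is therefore independent of connections that avoid $\cC$. By Russo's formula,
\[
-\ddp\Pe(A\not\to B)=\frac1{1-p}\sum_{\cC:\,\cC\cap B=\emptyset}\Pe(\cC_A=\cC)\sum_{(u,v)\in\partial\cC}\Pe(v\to B\text{ avoiding }\cC).
\]
Every $\cC$ that contributes to this sum satisfies the assumptions of Lemma \ref{lem:obstacle}. This gives \eqref{eq:key}.
\end{proof}

\section{Proof of Proposition \ref{prop:up}}\label{sec:up}
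\begin{proof}[Proof of Proposition \ref{prop:up}]
For fixed $n$, the probability $\Pe(R_n<y)$ decays exponentially as $y\to-\infty$, locally uniformly in $p$. The event depends on $O(|y|)$ edges, so the same holds for the derivative of its probability. We may therefore differentiate term by term:
\begin{equation}\label{eq:russo}
\ddp\ex R_n=2\sum_y\ddp\Pe(R_n\ge y)=\frac2p\sum_{y,e}\Pe\big(e\text{ is open and pivotal for }\{R_n\ge y\}\big).
\end{equation}
In this proof all paths run from row $0$ to row $n$. The edges between rows $t$ and $t+1$ form \emph{layer} $t$, which is ordered from left to right.

\emph{Step 1.} Let $\mathcal R(e)$ be the event that the greatest open path starting in $(-\infty,0]$ uses $e$. Let $\mathcal L_y(e)$ be the event that the least open path ending in $[y,\infty)$ uses $e$.

On $\{R_n\ge y\}$, both extremal paths join $(-\infty,0]$ to $[y,\infty)$. So an open pivotal edge lies on both, and the event in \eqref{eq:russo} is contained in $\mathcal R(e)\cap\mathcal L_y(e)$.

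\emph{Step 2.} We show that, for $e$ in layer $t$,
\begin{equation}\label{eq:neg}
\Pe\big(\mathcal R(e)\cap\mathcal L_y(e)\big)\le\frac{\Pe(\mathcal R(e))\,\Pe(\mathcal L_y(e))}{p\,\theta_t\theta_{n-t-1}}.
\end{equation}
We may assume that $\Pe(\mathcal L_y(e))>0$. Let $S'$ be the corridor of all paths through $e$. Let $S$ be the corridor of those that end in $[y,\infty)$. Then $S'\le S$ and $\Pe(E_{S'})=p\theta_t\theta_{n-t-1}$.

Let $D$ be the event that no open path ending in $[y,\infty)$ passes to the left of $e$. Then $\mathcal L_y(e)=E_S\cap D$. If a path $\sigma$ ends in $[y,\infty)$ and passes to the left of $e$, then so does $\sigma\wedge\pi$ for any $\pi\in S$. Hence $D$ satisfies the assumption of Lemma \ref{lem:compare}.

For $\pi\in S'$ with $\pi_0\le0$, let $\varphi(\pi)$ be the probability that $\omega\cup\pi$ contains no open path that starts in $(-\infty,0]$ and passes to the right of $e$. Put $\varphi(\pi)=0$ if $\pi_0>0$. Taking maxima with $\pi$ and using \eqref{eq:max} shows two things: the event defining $\varphi(\pi)$ depends only on the edges to the right of $\pi$, and $\varphi$ is nonincreasing in $\pi$.

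The event $\mathcal R(e)$ says that some open path from $(-\infty,0]$ uses $e$, and that none passes to the right of $e$. On $E_{S'}$, the first condition holds exactly when $\Gamma^-_{S'}$ starts in $(-\infty,0]$. On $E_S$, the same is true with $\Gamma^-_S$. By both parts of Lemma \ref{lem:compare},
\[
\Pe\big(\mathcal R(e)\mid\mathcal L_y(e)\big)=\ex\big[\varphi(\Gamma_S^-)\mid E_S\cap D\big]\le\ex\big[\varphi(\Gamma^-_{S'})\mid E_{S'}\big]=\Pe\big(\mathcal R(e)\mid E_{S'}\big).
\]
This is \eqref{eq:neg}.

\emph{Final Step.} The probabilities $\Pe(\mathcal R(e))$ sum to $1$ over each layer. By translation invariance, $\sum_y\Pe(\mathcal L_y(e))$ is the probability that the least open path ending in a fixed half-line uses, in layer $t$, an edge parallel to $e$. It is therefore at most $1$. Insert \eqref{eq:neg} into \eqref{eq:russo}, and use $\theta_t\theta_{n-t-1}\ge\theta_n^2$.
\end{proof}

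\section{Proof of Proposition \ref{prop:hole}}\label{sec:hole}
A \emph{hole} from $(y,k)$ to $(x,n)$, where $n\ge k+2$, is a pair $(\pi,\sigma)$ of open paths joining these two vertices such that:
\begin{itemize}
\item $\pi_j<\sigma_j$ for $k<j<n$;
\item the only open paths $\rho$ on $[k,n]$ with $\pi\le\rho\le\sigma$ are $\pi$ and $\sigma$.
\end{itemize}
Let $w_n(x)$ be the expected number of holes from $(0,0)$ to $(x,n)$. By reflection it is even in $x$.

\begin{proof}[Proof of Proposition \ref{prop:hole}]
Fix $(x,n)$ with $n\ge1$. Let $\mathcal M$ be the event that each of the two edges entering $(x,n)$ is the last edge of an open path from the origin. Call a hole ending at $(x,n)$ \emph{rooted} if its starting vertex is reached from the origin. If there is a rooted hole, then $\mathcal M$ occurs. We show that on $\mathcal M$ there is exactly one.

\emph{Step 1.} We prove existence. Among the open paths from the origin to $(x,n)$, let $\pi$ be the greatest with $\pi_{n-1}=x-1$, and let $\sigma$ be the least with $\sigma_{n-1}=x+1$. Let $k\le n-2$ be the last time before $n$ at which they agree. Then $\pi<\sigma$ on $(k,n)$.

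Let $\rho$ be an open path on $[k,n]$ with $\pi\le\rho\le\sigma$. Extend it to the origin along $\pi$. If $\rho_{n-1}=x-1$, then maximality of $\pi$ gives $\rho=\pi$ on $[k,n]$. Otherwise, minimality of $\sigma$ gives $\rho=\sigma$ there. So $(\pi,\sigma)$, restricted to $[k,n]$, is a rooted hole.

\emph{Step 2.} We prove uniqueness. Let $(\pi',\sigma')$ be a rooted hole that starts at time $k'$. Both of its paths extend to the origin, so $\pi'\le\pi$ and $\sigma\le\sigma'$ on $[k',n]$.

On this interval, $\pi\wedge\sigma'$ is an open path between $\pi'$ and $\sigma'$, and it passes through $(x-1,n-1)$. It therefore equals $\pi'$. Since $\pi'<\sigma'$ on $(k',n)$, we get $\pi=\pi'$ there. Likewise $\sigma=\sigma'$ there. In particular $k\le k'$, so $\pi_{k'}\le\sigma_{k'}$. On the other hand,
\[
\sigma_{k'}\le\sigma'_{k'}=\pi'_{k'}\le\pi_{k'}.
\]
So all four values agree. Thus $k=k'$, and the two holes coincide.

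\emph{Final Step.} Holes starting in row $k$ are independent of the edges up to row $k$. By Steps 1 and 2,
\[
\Pe(\mathcal M)=\sum_{k\le n-2}\sum_y\tau_k(y)\,w_{n-k}(x-y).
\]
In particular $w_n(x)\le\Pe(\mathcal M)\le\tau_n(x)$. By inclusion-exclusion,
\[
\tau_n(x)=p\tau_{n-1}(x-1)+p\tau_{n-1}(x+1)-\Pe(\mathcal M).
\]
Multiply by $z^ne^{\lambda x}$ and sum over $n\ge1$ and $x$. If $G=G(z,\lambda)$ is finite, then all the series converge, and
\[
G-1=2pz\cosh(\lambda)\,G-G\sum_{n,x}w_n(x)z^ne^{\lambda x}.
\]
Since $w_n$ is even, this is \eqref{eq:hole}.
\end{proof}

\end{document}
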